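\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,amsthm,mathtools}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sloc}{\mathrm{sloc}}
\newcommand{\jt}{\langle t\rangle}
\DeclarePairedDelimiter\norm{\lVert}{\rVert}

\begin{document}

\title[Spectral multipliers on discrete Heisenberg groups]{A spectral multiplier theorem with sharp regularity bound on discrete Heisenberg groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

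\begin{abstract}
For the Laplacian of a symmetric nearest neighbour random walk on the discrete Heisenberg group of dimension $d=2n+1$, we prove a Mikhlin--H\"ormander theorem under the sharp condition $s>d/2$, and under the sharp condition $s>d\,|1/p-1/2|$ on $\ell^p$. Previously, the growth degree $d+1$ was needed in place of $d$. The proof truncates the kernels along the spectrum of the center, using Farey arcs instead of dyadic intervals.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of the main result}

Let $\Gamma$ be a finitely generated group whose balls of radius $\rho\ge1$ have about $\rho^Q$ elements, and let $\mu$ be a symmetric probability measure whose support is finite and generates $\Gamma$. The Laplacian
\[
Lf=f-f*\mu
\]
is self-adjoint on $\ell^2(\Gamma)$ with spectrum in $[0,2]$. If $\Gamma$ is infinite, then $0$ is not an eigenvalue, so $F(L)$ is defined for every bounded Borel function $F:(0,\infty)\to\C$. We measure the smoothness of $F$ by the scale-invariant H\"older norms
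\[
\norm{F}_{C^s_\sloc}:=\sup_{t>0}\norm{F(t\,\cdot\,)\chi}_{C^s(\R)},
\]
where $\chi$ is a smooth function supported in $[1,4]$ with $\sum_{j\in\Z}\chi(2^j\lambda)=1$ for $\lambda>0$. Alexopoulos \cite{Al01} proved that $F(L)$ is of weak type $(1,1)$ and bounded on $\ell^p(\Gamma)$, $1<p<\infty$, if
\[
\norm{F}_{C^s_\sloc}<\infty\quad\text{for some }s>Q/2.
\]
His theorem has been extended to Markov chains, Hardy spaces and more abstract settings \cite{Al04,KM09,COSY20}. The threshold for the weak type estimate is always governed by the volume growth, and $Q/2$ is optimal on $\Z^Q$.

For sub-Laplacians on stratified Lie groups, the corresponding theorem is due to Christ \cite{Ch91} and Mauceri and Meda \cite{MM90}. There, volume growth does not determine the threshold. M\"uller and Stein \cite{MS94} and Hebisch \cite{He93} discovered that on the real Heisenberg group the right condition is $s>d/2$, where $d=Q-1$ is the dimension of the group. The bound $d\,|1/p-1/2|$ is necessary for a large class of sub-Laplacians \cite{MMN23}. For sufficient conditions depending on $p$ in terms of $L^2$-Sobolev norms, see Niedorf \cite{Ni24,Ni25} and the recent work of M\"uller, Niedorf, Seeger and Stovall \cite{MNSS26}.

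This raises the question whether the theorem of M\"uller--Stein and Hebisch has a discrete counterpart. As far as we know, no improvement of the exponent $Q/2$ has been obtained on any discrete group of polynomial growth. The continuous proofs use dilations and explicit Laguerre expansions, and neither is available. Already for the simple random walk on the three-dimensional discrete Heisenberg group, the harmonic oscillator is replaced by the critical almost Mathieu operator \cite{BVZ97}, whose spectrum is a Cantor set for every irrational frequency \cite{AJ09}.

We answer the question for the discrete Heisenberg groups. From now on, $\Gamma=\Z^n\times\Z^n\times\Z$ with the multiplication
\begin{equation}\label{eq:group}
(x,y,u)(x',y',u')=(x+x',y+y',u+u'+x\cdot y'),
\end{equation}
and
\[
d=2n+1,\qquad Q=2n+2.
\]
The standard generators are $a_j=(e_j,0,0)$ and $b_j=(0,e_j,0)$, $1\le j\le n$. We consider all symmetric probability measures supported exactly on these generators and their inverses:
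\begin{equation}\label{eq:mu}
\mu(a_j^{\pm1})=\alpha_j>0,\qquad \mu(b_j^{\pm1})=\beta_j>0,\qquad 2\sum_{j=1}^n(\alpha_j+\beta_j)=1.
\end{equation}

\begin{theorem}\label{thm:main}
Let $L$ be the Laplacian given by \eqref{eq:group} and \eqref{eq:mu}.
\begin{enumerate}
\item If $s>d/2$, then $\norm{F(L)}_{\ell^1\to\ell^{1,\infty}}\le C_s\norm{F}_{C^s_\sloc}$ for all $F$.
\item If $1<p<\infty$ and $s>d\,|1/p-1/2|$, then $\norm{F(L)}_{p\to p}\le C_{p,s}\norm{F}_{C^s_\sloc}$ for all $F$.
\item The estimate in (1) is false for $0<s<d/2$, and the estimate in (2) is false for $0<s<d\,|1/p-1/2|$.
\end{enumerate}
\end{theorem}

We also determine, up to a logarithm, the growth of the Schr\"odinger group.

\begin{theorem}\label{thm:schr}
For $1\le p\le\infty$ and $t\ge2$,
\[
c\,t^{d|1/p-1/2|}\le\norm{e^{itL}}_{p\to p}\le C\,(t^d\log^3t)^{|1/p-1/2|}.
\]
\end{theorem}

Thus, for $n=1$, the $\ell^1$-norm of $e^{itL}$ grows like $t^{3/2+o(1)}$, whereas counting points in balls gives $t^2$. The proofs use that the steps of the walk are standard generators, and we make no claim for other finitely supported measures. We also leave open the endpoint values of $s$, and whether the H\"older norms can be replaced by $L^2$-Sobolev norms.

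\subsection{Structure of the proof}

Our starting point is the method of Niedorf \cite{Ni24}, which we recall informally. If $|F|\le1$ and $\hat F$ is supported in $[-R,R]$, then the kernel of $F(L)$ has $\ell^2$-norm at most $1$ and essentially lives in the box $|x|,|y|\lesssim R$, $|u|\lesssim R^2$. H\"older's inequality on this box costs $R^{Q/2}$. In \cite{Ni24}, on a Lie group, the multiplier is truncated a second time, to the region where the frequency $\theta$ dual to the center has size $1/X$. The truncated kernel has a small $L^2$-norm, and it is concentrated where the first layer has size at most $X$. H\"older's inequality is then applied on these smaller boxes, which replaces $Q$ by $d$.

On $\Gamma$, the frequency $\theta$ lies on a circle, and the size of $\theta$ is no longer the only relevant quantity. Whenever $\theta/2\pi$ is rational, the fiber operator is periodic and its waves are not confined at all. So every rational number behaves like the point $\theta=0$. For each scale $X$, we therefore truncate $\theta$ to the Farey arcs
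\[
|\theta/2\pi-\nu/q|\le 1/(qX),\qquad q\le X.
\]
The arcs with a given denominator $q$ have total length $O(1/X)$. We show that on them only a proportion $O(R/(qX))$ of the squared $\ell^2$-norm reaches $|x|\ge X$, at least when $\alpha_j=\beta_j$; otherwise the proportion decays exponentially in $q$. Summing over $q$ leaves $R/X^2$, up to a logarithm. A step of the walk changes $u$ by at most $|x|$, so the part of the kernel with $|x|\sim X$ should lie in a box with at most $X\cdot R^{2n-1}\cdot RX$ points. For every $X$, its $\ell^1$-norm should then be at most
\[
(R^{2n}X^2)^{1/2}(R/X^2)^{1/2}=R^{d/2}.
\]
We make this count rigorous by weighted Plancherel estimates with weights on both layers, in the tradition of \cite{He93,MM13}. Close to the bottom of the spectrum, we combine it with a discrete form of the confinement $|x|\lesssim1/|\theta|$ used in \cite{Ni24}.

The estimate on Farey arcs draws on two ideas from the theory of the almost Mathieu operator. If $\alpha_j=\beta_j$, the fiber operator can be written in the chiral gauge \cite{KH90} as a Jacobi matrix with arbitrarily weak bonds. Jitomirskaya and Krasovsky \cite{JK19} used these bonds to bound the Hausdorff dimension of the spectrum by $1/2$. We use them to bound the flux of mass, by a trace norm argument related to \cite{SS89}. If $\alpha_j\ne\beta_j$, we use a quantitative version of an argument of Damanik and Tcheremchantsev \cite{DT07}, which rests on Herman's observation \cite{Her83} about the leading coefficient of the determinants.

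\subsection{Structure of the paper}

Section~\ref{sec:spec} introduces the fiber operators. Section~\ref{sec:arcs} contains the truncated estimates, and Section~\ref{sec:plancherel} turns them into weighted Plancherel estimates. Section~\ref{sec:geom} collects two lemmas on the word metric. In Section~\ref{sec:red}, the positive parts of Theorem~\ref{thm:main} are reduced to a dyadic estimate, which is proved in Section~\ref{sec:proof} along with the upper bound in Theorem~\ref{thm:schr}. The lower bounds are proved in Section~\ref{sec:sharp}.

\subsection{Notation}

We write $g=(x,y,u)$, and $|g|$ is the word length of $g$ with respect to the standard generators. Thus $|x|,|y|\le|g|$ and $|u|\le|g|^2$. Coordinates also stand for the corresponding multiplication operators. The convolution is $f*K(g)=\sum_{g'}f(g')K(g'^{-1}g)$, so that $F(L)f=f*(F(L)\delta_e)$. We put $\jt=2+|t|$, $\T=\R/2\pi\Z$, and $\hat G(r)=\int G(\lambda)e^{-ir\lambda}\,d\lambda$. Constants in $\lesssim$ may depend on $n$, on $\mu$, and on auxiliary parameters such as $p,s,\eps,N$. They never depend on $\theta,t,\tau,q,X$ or $R$.

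\section{Spectral theory of Laplacians on discrete Heisenberg groups}\label{sec:spec}

The right translations by $a_j$ and $b_j$ are the unitary operators
\[
A_jf(g)=f(x+e_j,y,u),\qquad B_jf(g)=f(x,y+e_j,u+x_j),
\]
and
\begin{equation}\label{eq:L}
L=\sum_{j=1}^n\big(\alpha_j(1-A_j)^*(1-A_j)+\beta_j(1-B_j)^*(1-B_j)\big).
\end{equation}
Replacing $(x_j,y_j,u)$ by $(-y_j,x_j,u-x_jy_j)$ defines an automorphism of $\Gamma$ which maps $a_j$ to $b_j$ and $b_j$ to $a_j^{-1}$, and fixes the other generators. We may therefore assume that $\alpha_j\le\beta_j$ for all $j$.

For $z\in\C$, let $\K_z=e^{-zL}\delta_e$. For $\tau\ge1$ and $N\ge0$, we have
\begin{equation}\label{eq:heat}
\begin{gathered}
\norm{|g|^N\K_\tau}_1\lesssim\tau^{N/2},\qquad \norm{|g|^N\K_\tau}_2\lesssim\tau^{N/2-Q/4},\\
\norm{\K_\tau(g'\,\cdot\,)-\K_\tau}_1\lesssim|g'|\,\tau^{-1/2}\quad\text{for all }g'\in\Gamma.
\end{gathered}
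\end{equation}
Indeed, let $\mu_0=(\delta_e+\mu)/2$. By \cite[Theorem~5.1]{HS93}, the convolution powers satisfy $\mu_0^{*m}(g)\le Cm^{-Q/2}e^{-|g|^2/Cm}$ for $m\ge1$, and their first differences along generators obey the same bound with an extra factor $m^{-1/2}$. Now sum over $m$ in $\K_\tau=\sum_me^{-2\tau}(2\tau)^m\mu_0^{*m}/m!$, and use $\K_\tau(g^{-1})=\K_\tau(g)$.

We will often use Duhamel's formula
\begin{equation}\label{eq:duhamel}
[D,e^{-zL}]=-\int_0^ze^{-(z-w)L}[D,L]e^{-wL}\,dw,
\end{equation}
both for $L$ and for its fibers. Here $D$ will be a coordinate, a bounded operator, or a sum of the two, and the formula is applied to rapidly decreasing functions. It follows by expanding in power series.

Let $f^\theta(x,y)=\sum_uf(x,y,u)e^{-i\theta u}$, so that $\norm{f}_2^2=\frac1{2\pi}\int_{-\pi}^\pi\norm{f^\theta}_2^2\,d\theta$. On $\ell^2(\Z^2)$, define
\[
Af(x,y)=f(x+1,y),\qquad Bf(x,y)=e^{i\theta x}f(x,y+1),
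\]
and, for $0<\alpha\le\beta$, the Harper operator
\[
h=h^\theta=\alpha(1-A)^*(1-A)+\beta(1-B)^*(1-B).
\]
Put $k_z^\theta=e^{-zh^\theta}\delta_0$. By \eqref{eq:L}, the fiber of $L$ at $\theta$ is a sum of $n$ such operators acting in separate pairs of variables. Hence
\begin{equation}\label{eq:tensor}
\K_z^\theta(x,y)=\prod_{j=1}^nk_{z,j}^\theta(x_j,y_j),
\end{equation}
where $k^\theta_{z,j}$ is formed with $(\alpha,\beta)=(\alpha_j,\beta_j)$.

After a Fourier transform in $y$, with dual variable $\eta$, the operator $B$ becomes multiplication by $e^{i(\eta+\theta x)}$, and $h^\theta$ becomes the family of almost Mathieu operators
\begin{equation}\label{eq:amo}
H_\eta f(x)=\alpha\big(2f(x)-f(x+1)-f(x-1)\big)+\beta\big(2-2\cos(\eta+\theta x)\big)f(x)
\end{equation}
on $\ell^2(\Z)$. For a bounded function $\phi$ on $\T$, let $\phi[B]$ be the operator corresponding to multiplication by $\phi(\eta+\theta x)$. Direct computation gives
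\begin{equation}\label{eq:comm}
\begin{aligned}
[h,\phi[B]]&=-\alpha A\,(\phi-\phi(\cdot-\theta))[B]-\alpha A^*(\phi-\phi(\cdot+\theta))[B],\\
[h,x]&=-\alpha A+\alpha A^*.
\end{aligned}
\end{equation}
For $0<\varrho\le1$, let $\Pi_\varrho=\phi[B]$, where $\phi$ is the indicator function of the set of points of $\T$ at distance at least $\varrho$ from $0$.

\begin{lemma}\label{lem:fiber}
There is $c>0$ such that the following statements hold for $|\theta|\le\pi$.
\begin{enumerate}
\item $h^\theta\ge c|\theta|$.
\item If $\tau\ge1$, $t\in\R$ and $m\ge0$, then
\[
\norm{h^mk^\theta_{\tau+it}}_2\lesssim\tau^{-m-1/2}\quad\text{and}\quad\norm{xk^\theta_\tau}_2\lesssim e^{-c\tau|\theta|/4}.
\]
\item For every integer $N\ge0$, we have $\norm{\Pi_\varrho f}_2\le C_{\varrho,N}\norm{h^Nf}_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\norm{f}_2=1$ and $\omega=\norm{(1-A)f}_2+\norm{(1-B)f}_2$. Since $AB=e^{i\theta}BA$, we have $[1-A,1-B]=(e^{i\theta}-1)BA$. Pairing this identity with $f$ gives
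\[
|e^{i\theta}-1|(1-\omega)\le|e^{i\theta}-1|\,|(BAf,f)|\le2\norm{(1-A)f}_2\norm{(1-B)f}_2\le\omega^2.
\]
Hence $(hf,f)\gtrsim\omega^2\gtrsim|\theta|$.

(2) Expanding $\exp(\tau\alpha(A+A^*)+\tau\beta(B+B^*))$ shows that $|k_\tau^\theta|\le k_\tau^0$. The function $k^0_\tau$ is a heat kernel on $\Z^2$, so $\norm{k^\theta_{\tau/2}}_2\lesssim\tau^{-1/2}$ and $\norm{x^2k^\theta_\tau}_2\lesssim\tau^{1/2}$. The first claim follows from the spectral theorem. The second follows from (1) and
\[
\norm{xk^\theta_\tau}_2^2\le\norm{x^2k_\tau^\theta}_2\norm{k^\theta_\tau}_2\le\norm{x^2k_\tau^\theta}_2\,e^{-c\tau|\theta|/2}\norm{k^\theta_{\tau/2}}_2.
\]

(3) We use induction on $N$, the case $N=0$ being trivial. By (1), we may assume that $|\theta|\le\varrho/4$. Take a Lipschitz function $\phi:\T\to[0,1]$ which vanishes within distance $\varrho/2$ of $0$ and equals $1$ at distance at least $\varrho$. The quadratic form of $h$ is bounded below on the range of $\phi[B]$. So \eqref{eq:comm} gives
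\[
\norm{\Pi_\varrho f}_2\le\norm{\phi[B]f}_2\lesssim\norm{h\phi[B]f}_2\lesssim\norm{\Pi_{\varrho/2}hf}_2+|\theta|\norm{\Pi_{\varrho/4}f}_2.
\]
By induction and (1), this is $\lesssim\norm{h^Nf}_2+|\theta|\norm{h^{N-1}f}_2\lesssim\norm{h^Nf}_2$.
\end{proof}

\section{Truncated estimates on Farey arcs}\label{sec:arcs}

For integers $1\le q\le X$, let $\M(q,X)$ be the set of $\theta\in\T$ such that
\[
|\theta/2\pi-\nu/q|\le1/(qX)\quad\text{for some integer $\nu$ coprime to $q$}.
\]
This set has measure at most $4\pi/X$. By Dirichlet's theorem, the sets $\M(q,X)$, $1\le q\le X$, cover $\T$. If $\theta\in\M(q,X)$ and $0\le j<q$, then $j\theta$ lies within $2\pi/q$ of $2\pi j\nu/q$. Consequently,
\begin{equation}\label{eq:dense}
\text{every point of $\T$ lies within $3\pi/q$ of some $j\theta$ with $0\le j<q$.}
\end{equation}

\begin{theorem}[Truncated estimates]\label{thm:arcs}
There are $C,c>0$, depending only on $\alpha$ and $\beta$, such that for all $t\in\R$ and $\theta\in\M(q,X)$,
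\[
\sum_{|x|\ge2X}\sum_{y\in\Z}|k^\theta_{it}(x,y)|^2\le
\begin{cases}
C|t|/(qX)&\text{if }\alpha=\beta,\\
C\jt^4e^{-cq}&\text{if }\alpha<\beta.
\end{cases}
\]
\end{theorem}

\begin{proof}
After rescaling time, we may assume that $\alpha=1$.

\smallskip
(1) \textit{The chiral gauge.} Suppose that $\beta=1$. The unitary operator $Sf(x,y)=e^{-i\theta xy}f(-y,x)$ satisfies $AS=SB$, $BS=SA^*$ and $S\delta_0=\delta_0$. Thus $|k_{it}^\theta(x,y)|=|k_{it}^\theta(-y,x)|$. As $|x|\le\max\{|x+y|,|x-y|\}$, it suffices to bound $\sum_{|l|\ge2X}W(l)$, where
\[
W(l)=\sum_{x+y=l}|k^\theta_{it}(x,y)|^2.
\]
Write $f(x,y)=e^{i\theta y(y-1)/2}\tilde f(x+y,y)$. In the variables $(m,y)$, $m=x+y$, the operators $A$ and $B$ send $\tilde f$ to $\tilde f(m+1,y)$ and $e^{i\theta m}\tilde f(m+1,y+1)$. A Fourier transform in $y$ therefore turns $h$ into the family $4-J_\eta$, where
\[
J_\eta f(m)=c_mf(m+1)+\bar c_{m-1}f(m-1),\qquad c_m=1+e^{i(\eta+m\theta)}.
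\]
Translating $m$ amounts to translating $\eta$. Hence Plancherel's theorem gives
\begin{equation}\label{eq:cov}
W(m-m')=\frac1{2\pi}\int_\T|e^{itJ_\eta}(m,m')|^2\,d\eta\quad\text{for all }m,m'\in\Z.
\end{equation}

\smallskip
(2) \textit{The flux through a weak bond.} Fix $\eta$. By \eqref{eq:dense}, there is $0\le j<q$ with $|c_j|\le3\pi/q$. Let $E$ be the projection onto $\ell^2(\{m>j\})$. The commutator $[E,J_\eta]$ has trace norm $2|c_j|$. By Duhamel's formula, $[E,e^{itJ_\eta}]$ has trace norm at most $2|t||c_j|$. Its operator norm is at most $2$, so its squared Hilbert--Schmidt norm is at most $4|t||c_j|$. This means that
\[
\sum_{\min\{m,m'\}\le j<\max\{m,m'\}}|e^{itJ_\eta}(m,m')|^2\le\frac{12\pi|t|}q.
\]
Since $0\le j<X$, this sum contains all pairs with $|m-m'|\ge2X$ and $-X<\min\{m,m'\}\le0$. That set of pairs does not depend on $\eta$, and each difference $l$ with $|l|\ge2X$ occurs in it $X$ times. Integrating in $\eta$ and using \eqref{eq:cov}, we obtain
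\[
X\sum_{|l|\ge2X}W(l)\le12\pi|t|/q.
\]
This proves the first case.

\smallskip
(3) \textit{A block with large determinant.} Now suppose that $\beta>1$. We may assume that $N:=\lfloor q/6\pi\rfloor\ge1$. Consider the rectangle bounded by the lines $\operatorname{Im}z=\pm1/\jt$, $\operatorname{Re}z=-1$ and $\operatorname{Re}z=5+4\beta$, and let $z$ lie on its boundary. The resolvents at $z$ of the operator $H_\eta$ in \eqref{eq:amo}, and of its restrictions to intervals and half-lines, have norm at most $\jt$.

Let $\Delta(\eta)$ be the determinant of the restriction of $H_\eta-z$ to $[1,N]$. It is a trigonometric polynomial of degree $N$ whose leading coefficient has modulus $\beta^N$, so $\norm{\Delta}_\infty\ge\beta^N$. By Bernstein's inequality, $|\Delta|\ge\beta^N/2$ on an interval of length $1/N$. Given $\eta$, property \eqref{eq:dense} thus provides $0\le j<q$ with
\[
|\Delta(\eta+j\theta)|\ge\beta^N/2.
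\]

\smallskip
(4) \textit{Decay of the resolvent.} Let $\mathcal G$, $\mathcal G_+$ and $\mathcal G_I$ be the resolvents at $z$ of $H_\eta$ on $\Z$, on $[j+1,\infty)$ and on $I=[j+1,j+N]$. Restricting the equation $(H_\eta-z)\mathcal G\delta_0=\delta_0$ to $[j+1,\infty)$ shows that
\[
\mathcal G(x,0)=\mathcal G_+(x,j+1)\,\mathcal G(j,0)\quad\text{for }x>j.
\]
Extending $\mathcal G_I\delta_{j+1}$ by zero and applying the half-line operator shows that
\[
\mathcal G_+(x,j+1)=\mathcal G_+(x,j+N+1)\,\mathcal G_I(j+N,j+1)\quad\text{for }x>j+N.
\]
By Cramer's rule, $|\mathcal G_I(j+N,j+1)|=|\Delta(\eta+j\theta)|^{-1}$. Since $j+N<2X$, it follows that
\[
\norm{\one_{x\ge2X}\,\mathcal G\delta_0}_2\le2\jt^2\beta^{-N}.
\]
The same bound holds for $x\le-2X$, because reflection in $x$ replaces $\theta$ by $-\theta\in\M(q,X)$. We have $|e^{-itz}|\le e$ on the rectangle, so Cauchy's integral formula gives $\norm{\one_{|x|\ge2X}\,e^{-itH_\eta}\delta_0}_2\lesssim\jt^2\beta^{-N}$. Squaring and integrating in $\eta$ proves the second case.
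\end{proof}

\begin{corollary}\label{cor:diff}
For all $t\in\R$ and $1\le j\le n$, we have $\norm{x_j\K_{it}}_2\lesssim\jt^{1/2}\log\jt$.
\end{corollary}

\begin{proof}
The function $L^m\delta_e$ is supported in $|g|\le m$ and has $\ell^1$-norm at most $2^m$. Since $(2|t|)^m/m!\le2^{-m}$ for $m>12\jt$, the exponential series gives
\begin{equation}\label{eq:tail}
\sum_{|g|>12\jt}|g|\,|\K_{it}(g)|\lesssim1.
\end{equation}
Let $1\le X\le12\jt$. Each factor in \eqref{eq:tensor} has norm $1$ when $z=it$. We cover $\T$ by the sets $\M(q,X)$ and apply Theorem~\ref{thm:arcs} to the $j$-th factor. This yields
\[
\sum_{|x_j|\ge2X}|\K_{it}(g)|^2\lesssim\frac1X\sum_{q=1}^X\Big(\frac{|t|}{qX}+\min\{1,\jt^4e^{-cq}\}\Big)\lesssim\frac{\jt\log\jt}{X^2}.
\]
Multiply by $X^2$, sum over the $O(\log\jt)$ dyadic values of $X$, and use \eqref{eq:tail}.
\end{proof}

\begin{remark}
Let $\alpha=\beta$, and suppose that for every $\eps>0$ there is $c_\eps>0$ with $|\theta/2\pi-\nu/q|\ge c_\eps q^{-2-\eps}$ for all fractions $\nu/q$. This holds for almost every $\theta$. Then $\theta\in\M(q,X)$ forces $q^{1+\eps}\ge c_\eps X$, and the same dyadic summation gives
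\[
\int_\T\sum_{x\in\Z}x^2\,|e^{-itH_\eta}(x,0)|^2\,d\eta\le C_{\theta,\eps}\jt^{1+\eps}.
\]
Thus the phase-averaged transport of the critical almost Mathieu operator is at most diffusive. We do not use this fact. Lower bounds for such moments were proved in \cite{BGS02}.
\end{remark}

\section{Weighted Plancherel estimates}\label{sec:plancherel}

A Mikhlin--H\"ormander theorem requires a version of Corollary~\ref{cor:diff} at each energy scale $1/\tau$. As there are no dilations, this needs a separate argument.

\begin{proposition}\label{prop:heat}
Let $\eps>0$. For all $\tau\ge1$, $t\in\R$ and $1\le j\le n$,
\[
\norm{x_j\K_{\tau+it}}_2\lesssim\tau^{1/2-Q/4}(1+|t|/\tau)^{1/2+\eps}.
\]
\end{proposition}

\begin{proof}
Put $R=1+|t|/\tau$, and fix an integer $N\ge2+Q/(2\eps)$.

\smallskip
(1) \textit{Long times.} Suppose that $|t|>\tau^N$, so that $R\ge\tau^{N-1}$. The coordinate $x_j$ is a homomorphism, which gives the Leibniz rule
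\begin{equation}\label{eq:leibniz}
x_j(f*K)=(x_jf)*K+f*(x_jK).
\end{equation}
Apply it to $\K_{\tau+it}=\K_{it}*\K_\tau$. Young's inequality, Corollary~\ref{cor:diff} and \eqref{eq:heat} yield
\[
\norm{x_j\K_{\tau+it}}_2\lesssim\jt^{1/2}\log\jt+\tau^{1/2}\lesssim(\tau R)^{1/2+\eps/2}.
\]
This suffices, since $\tau^{Q/4+\eps/2}\le R^{\eps/2}$ by the choice of $N$.

\smallskip
(2) \textit{Short times.} Suppose that $|t|\le\tau^N$. We work in a fiber with $0<|\theta|\le\pi$. By \eqref{eq:comm}, $\norm{[h,x]f}_2\lesssim\norm{h^{1/2}f}_2$. Hence \eqref{eq:duhamel} and Lemma~\ref{lem:fiber}(2) give
\begin{equation}\label{eq:short1}
\norm{xk^\theta_{\tau+it}}_2\lesssim\norm{xk^\theta_\tau}_2+|t|\tau^{-1}.
\end{equation}
For a second estimate, we use the almost conserved quantity
\[
D=x-\theta^{-1}\phi[B],\qquad\phi(r)=\arcsin(\sin r).
\]
The function $\phi$ is $1$-Lipschitz, and $\phi(r)=r$ for $|r|\le\pi/2$. If $|\theta|\le1/2$, the two commutators in \eqref{eq:comm} therefore cancel on the range of $1-\Pi_1$, and $\norm{[h,D]f}_2\lesssim\norm{\Pi_1f}_2$. If $|\theta|>1/2$, we still have $\norm{[h,D]f}_2\lesssim\norm{f}_2$. By parts (3) and (1) of Lemma~\ref{lem:fiber}, in both cases
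\[
\norm{[h,D]f}_2\lesssim\norm{h^Nf}_2.
\]
Moreover, $|\phi(r)|\lesssim|1-e^{ir}|$, so $\norm{\phi[B]f}_2\lesssim\norm{h^{1/2}f}_2$. Applying \eqref{eq:duhamel} to $D$ and using Lemma~\ref{lem:fiber}(2), we obtain
\begin{equation}\label{eq:short2}
\norm{xk^\theta_{\tau+it}}_2\lesssim\norm{xk^\theta_\tau}_2+|\theta|^{-1}\tau^{-1}+|t|\tau^{-N}.
\end{equation}
Use \eqref{eq:short1} for $|t\theta|\le1$ and \eqref{eq:short2} otherwise. With Lemma~\ref{lem:fiber}(2), this gives
\[
\int_{-\pi}^\pi\norm{xk^\theta_{\tau+it}}_2^2\,d\theta\lesssim\tau^{-1}+|t|\tau^{-2}+t^2\tau^{-2N}\lesssim\tau^{-1}R.
\]
Each of the other $n-1$ factors in \eqref{eq:tensor} has squared norm $O(\tau^{-1})$. Hence $\norm{x_j\K_{\tau+it}}_2^2\lesssim\tau^{-n}R=\tau^{1-Q/2}R$.
\end{proof}

We now pass to general multipliers without losing derivatives. For $R\ge2$, let $\mathcal B_R$ be the space of Schwartz functions $G$ on $\R$ with $\hat G$ supported in $[-R,R]$, and put
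\[
\norm{G}_*=\norm{G}_\infty+\norm{G}_2.
\]
Every $G\in\mathcal B_R$ is entire, and Bernstein's inequality gives $\norm{G^{(m)}}_\infty\le R^m\norm{G}_\infty$.

\begin{proposition}\label{prop:weighted}
Let $\eps>0$. For all $\tau\ge1$, $R\ge2$, $G\in\mathcal B_R$ and $\kappa\in[1,2]$,
\begin{align}
\norm{x_j\,G(\tau L)\K_{\kappa\tau}}_2&\lesssim\tau^{1/2-Q/4}R^{1/2+\eps}\norm{G}_\infty,\label{eq:wx}\\
\norm{u\,G(\tau L)\K_{2\tau}}_2&\lesssim\tau^{1-Q/4}R^{3/2+\eps}\norm{G}_*.\label{eq:wu}
\end{align}
\end{proposition}

\begin{proof}
(1) \textit{The first layer.} We use a simple double operator integral, cf.\ \cite{BS03}. The operator $L'f=f-\mu*f$ is self-adjoint with spectrum in $[0,2]$ and commutes with $L$. By \eqref{eq:leibniz},
\[
x_jL^m\delta_e=\sum_{l=0}^{m-1}L'^{\,l}L^{m-1-l}(x_jL\delta_e).
\]
Let $\mathfrak m$ be the joint spectral measure of $(L,L')$ associated with the vector $x_jL\delta_e$. Summing power series, we find that for every entire function $F$,
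\begin{equation}\label{eq:doi}
\norm{x_jF(L)\delta_e}_2^2=\int_{[0,2]^2}\Big|\frac{F(\lambda)-F(\lambda')}{\lambda-\lambda'}\Big|^2\,d\mathfrak m(\lambda,\lambda'),
\end{equation}
where the quotient is extended continuously to the diagonal.

Let $F(\lambda)=G(\tau\lambda)e^{-\kappa\tau\lambda}$ and $F_r(\lambda)=e^{-(\kappa+ir)\tau\lambda}$. For $\lambda\le\lambda'$ and $v=\tau(\lambda'-\lambda)$, we have
\begin{align*}
|F(\lambda)-F(\lambda')|&\lesssim e^{-\kappa\tau\lambda}\min\{1,Rv\}\norm{G}_\infty,\\
|F_r(\lambda)-F_r(\lambda')|&=e^{-\kappa\tau\lambda}|1-e^{-\kappa v}e^{-irv}|\ge\tfrac12e^{-\kappa\tau\lambda}|1-e^{irv}|.
\end{align*}
Since $R^{-1}\int_0^R|1-e^{irv}|^2\,dr\sim\min\{1,Rv\}^2$, two applications of \eqref{eq:doi} give
\[
\norm{x_jF(L)\delta_e}_2^2\lesssim\norm{G}_\infty^2\,\frac1R\int_0^R\norm{x_j\K_{(\kappa+ir)\tau}}_2^2\,dr.
\]
Now \eqref{eq:wx} follows from Proposition~\ref{prop:heat}.

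\smallskip
(2) \textit{The center.} From the formulas for $A_j$ and $B_j$, we get
\begin{equation}\label{eq:uL}
[u,L]=\sum_{j=1}^n\beta_j(B_j-B_j^*)x_j.
\end{equation}
By \eqref{eq:L}, $\norm{(B_j-B_j^*)e^{-\sigma L}}_{2\to2}\lesssim\sigma^{-1/2}$ for $\sigma>0$. Taking adjoints gives
\begin{equation}\label{eq:smooth}
\norm{e^{-\sigma L}[u,L]f}_2\lesssim\sigma^{-1/2}\sum_{j=1}^n\norm{x_jf}_2.
\end{equation}
We write
\[
u\,G(\tau L)\K_{2\tau}=e^{-\tau L}G(\tau L)(u\K_\tau)+[u,e^{-\tau L}]G(\tau L)\K_\tau+e^{-\tau L}[u,G(\tau L)]\K_\tau.
\]
The first term has norm $\lesssim\tau^{1-Q/4}\norm{G}_\infty$ by \eqref{eq:heat}. By \eqref{eq:duhamel}, \eqref{eq:smooth} and \eqref{eq:wx}, the second has norm
\[
\lesssim\sum_j\int_0^\tau(\tau-\sigma)^{-1/2}\norm{x_jG(\tau L)\K_{\tau+\sigma}}_2\,d\sigma\lesssim\tau^{1-Q/4}R^{1/2+\eps}\norm{G}_\infty.
\]
For the third term, Fourier inversion and \eqref{eq:duhamel} give
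\[
[u,G(\tau L)]=i\tau\int_{-R}^RG_r(\tau L)[u,L]e^{ir\tau L}\,dr,\qquad G_r(\lambda)=\frac{\operatorname{sgn}r}{2\pi}\int_{I_r}\hat G(\zeta)e^{i(\zeta-r)\lambda}\,d\zeta,
\]
where $I_r=[r,R]$ for $r>0$ and $I_r=[-R,r]$ for $r<0$. Up to a unimodular factor, $G_r$ is the convolution of $G$ with a function bounded by $\min\{R,|\lambda|^{-1}\}$. Hence $\norm{G_r}_\infty\lesssim\norm{G}_*\log R$. We commute $e^{-\tau L}$ past $G_r(\tau L)$, and apply \eqref{eq:smooth} and Proposition~\ref{prop:heat} with $\eps/2$. The third term then has norm
\[
\lesssim\tau R\cdot\norm{G}_*\log R\cdot\tau^{-1/2}\cdot\tau^{1/2-Q/4}R^{1/2+\eps/2}.
\]
This proves \eqref{eq:wu}.
\end{proof}

\section{The geometry of the Cayley graph}\label{sec:geom}

With the left-invariant distance $|g^{-1}g'|$ and counting measure, $\Gamma$ is a space of homogeneous type. The first lemma is the form of H\"older's inequality that replaces the volume $\rho^Q$ of a ball by the volume of a smaller box.

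\begin{lemma}\label{lem:box}
For all $\sigma_1,\sigma_2,\rho\ge1$ and all functions $f$ on $\Gamma$,
\[
\sum_{|g|\le\rho}|f(g)|\lesssim\big(\sigma_1\sigma_2\rho^{2n-1}\log(2+\rho/\sigma_1)\big)^{1/2}\Big(\norm{f}_2+\frac{\norm{x_1f}_2}{\sigma_1}+\frac{\norm{uf}_2}{\sigma_2}\Big).
\]
\end{lemma}

\begin{proof}
Let $w=1+|x_1|/\sigma_1+|u|/\sigma_2$. Then $\sum_uw^{-2}\lesssim\sigma_2(1+|x_1|/\sigma_1)^{-1}$. Summing over $|x_1|\le\rho$ gives $O(\sigma_1\sigma_2\log(2+\rho/\sigma_1))$. The other $2n-1$ coordinates take $O(\rho^{2n-1})$ values. Now apply the Cauchy--Schwarz inequality.
\end{proof}

The second lemma is a form of finite propagation speed. The use of Chebyshev polynomials for this purpose goes back to \cite{Ca85}; see also \cite{Al01}.

\begin{lemma}\label{lem:prop}
Let $N\ge1$ be an integer. For all $\tau,\rho\ge1$, $R\ge2$ and $G\in\mathcal B_R$,
\[
\norm{\one_{|g|>2\rho}\,G(\tau L)\K_{2\tau}}_2\lesssim(R\tau^{1/2}/\rho)^N\tau^{-Q/4}\norm{G}_\infty.
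\]
\end{lemma}

\begin{proof}
Let $\norm{G}_\infty=1$, $F(\lambda)=G(\tau\lambda)e^{-\tau\lambda}$ and $\phi(r)=F(1-\cos r)$. By the chain rule, $\phi^{(N)}(r)$ is a sum of terms bounded by
\[
C(R\tau)^me^{-\tau(1-\cos r)}|\sin r|^l\lesssim R^m\tau^{m-l/2},\qquad m\le N,\quad l\ge\max\{0,2m-N\}.
\]
Hence $\norm{\phi^{(N)}}_\infty\lesssim(R\tau^{1/2})^N$. The function $\phi$ is even, so Jackson's theorem provides a polynomial $\mathcal P$ of degree at most $\rho$ with $|F-\mathcal P|\lesssim(R\tau^{1/2}/\rho)^N$ on $[0,2]$. The function $\mathcal P(L)(\one_{|g|\le\rho}\K_\tau)$ vanishes for $|g|>2\rho$. Therefore
\[
\norm{\one_{|g|>2\rho}F(L)\K_\tau}_2\lesssim\norm{\one_{|g|>\rho}\K_\tau}_2+(R\tau^{1/2}/\rho)^N\norm{\K_\tau}_2,
\]
and \eqref{eq:heat} completes the proof.
\end{proof}

\section{Reduction of Theorem~\ref{thm:main} to dyadic spectral multipliers}\label{sec:red}

The following reduction is a standard Calder\'on--Zygmund argument.

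\begin{proposition}\label{prop:red}
Suppose that for every $s_0>d/2$ there is $\eps\in(0,1)$ such that
\begin{equation}\label{eq:dyadic}
\norm{(1+|g|\tau^{-1/2})^\eps\,G(\tau L)\K_{2\tau}}_1\lesssim R^{s_0}\norm{G}_*
\end{equation}
for all $\tau\ge1$, $R\ge2$ and $G\in\mathcal B_R$. Then parts (1) and (2) of Theorem~\ref{thm:main} hold.
\end{proposition}

\begin{proof}
Let $s>0$ and $\norm{F}_{C^s_\sloc}=1$. For $j\ge0$, put
\[
M_j(\lambda)=\lambda^{-1}e^{3\lambda}F(2^{-j}\lambda)\chi(\lambda).
\]
These functions are supported in $[1,4]$ and uniformly bounded in $C^s$. A Littlewood--Paley decomposition gives $M_j=\sum_{\iota\ge1}M_{j,\iota}$, with $M_{j,\iota}\in\mathcal B_{2^\iota}$ and $|M_{j,\iota}(\lambda)|\lesssim2^{-\iota s}(1+|\lambda|)^{-2}$. The functions $G_{j,\iota}(\lambda)=\lambda M_{j,\iota}(\lambda)$ also lie in $\mathcal B_{2^\iota}$, and
\[
\norm{G_{j,\iota}}_*\lesssim2^{-\iota s},\qquad\sum_{j\ge0}|G_{j,\iota}(2^j\lambda)|\lesssim2^{-\iota s}\quad\text{for all }\lambda>0.
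\]
Since $\sum_{j\ge0}\chi(2^j\lambda)=1$ on $(0,2]$, we have
\[
F(L)=\sum_{\iota\ge1}T_\iota,\qquad T_\iota=\sum_{j\ge0}G_{j,\iota}(2^jL)e^{-3\cdot2^jL},\qquad\norm{T_\iota}_{2\to2}\lesssim2^{-\iota s}.
\]
These series converge strongly on $\ell^2$. By Fatou's lemma, it is enough to estimate finite partial sums uniformly.

With $\tau=2^j$, the kernel of the $j$-th term of $T_\iota$ is $K_{j,\iota}=\K_\tau*(G_{j,\iota}(\tau L)\K_{2\tau})$. Let $s_0>d/2$. By \eqref{eq:dyadic} and \eqref{eq:heat},
\begin{align*}
\norm{(1+|g|2^{-j/2})^\eps K_{j,\iota}}_1&\lesssim2^{\iota(s_0-s)},\\
\norm{K_{j,\iota}(g'^{-1}\,\cdot\,)-K_{j,\iota}}_1&\lesssim|g'|2^{-j/2}\,2^{\iota(s_0-s)}.
\end{align*}
Use the first bound if $2^{j/2}\le|g'|$ and the second otherwise. This gives H\"ormander's condition
\begin{equation}\label{eq:horm}
\sup_{g'\in\Gamma}\sum_{j\ge0}\sum_{|g|>2|g'|}|K_{j,\iota}(g'^{-1}g)-K_{j,\iota}(g)|\lesssim2^{\iota(s_0-s)}.
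\end{equation}
By the Calder\'on--Zygmund theorem on spaces of homogeneous type \cite[Chapter~III]{CW71}, the weak $(1,1)$ norm of a convolution operator is bounded by a constant times the sum of its $\ell^2$-norm and its H\"ormander constant. If $s>d/2$, we choose $s_0<s$ and sum \eqref{eq:horm} over $\iota$. This proves part (1).

For part (2), we may assume that $1<p<2$, by duality and the spectral theorem. Choose $s_0>d/2$ with $s_0(2/p-1)<s$. The operator $T_\iota$ has weak $(1,1)$ norm $O(2^{\iota(s_0-s)})$. The Marcinkiewicz interpolation theorem gives
\[
\norm{T_\iota}_{p\to p}\lesssim2^{\iota(s_0(2/p-1)-s)},
\]
which is summable in $\iota$.
\end{proof}

\section{Proof of the upper bounds}\label{sec:proof}

Parts (1) and (2) of Theorem~\ref{thm:main} now follow from the next statement.

\begin{proposition}
For every $s_0>d/2$, there is $\eps\in(0,1)$ such that \eqref{eq:dyadic} holds.
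\end{proposition}

\begin{proof}
Let $\norm{G}_*=1$, $r=\tau^{1/2}$, $K=G(\tau L)\K_{2\tau}$ and $\rho=2rR^{1+\eps}$.

\smallskip
(1) \textit{The error term.} The shell $2^m\rho<|g|\le2^{m+1}\rho$, $m\ge0$, has $O((2^m\rho)^Q)$ points. By the Cauchy--Schwarz inequality and Lemma~\ref{lem:prop},
\[
\sum_{|g|>\rho}(1+|g|/r)^\eps|K(g)|\lesssim\sum_{m\ge0}(2^mR^{1+\eps})^{Q/2+\eps}(2^mR^\eps)^{-N}\lesssim1
\]
if $N$ is large enough in terms of $\eps$.

\smallskip
(2) \textit{The main term.} Put $\sigma_1=rR^{1/2}$ and $\sigma_2=r^2R^{3/2}$. Proposition~\ref{prop:weighted} and \eqref{eq:heat} give
\[
\norm{K}_2+\sigma_1^{-1}\norm{x_1K}_2+\sigma_2^{-1}\norm{uK}_2\lesssim r^{-Q/2}R^\eps.
\]
On the other hand,
\[
\sigma_1\sigma_2\rho^{2n-1}\log(2+\rho/\sigma_1)\lesssim r^QR^{d+2n\eps}.
\]
The weight is $O(R^{2\eps})$ on the ball $|g|\le\rho$. So Lemma~\ref{lem:box} yields
\[
\sum_{|g|\le\rho}(1+|g|/r)^\eps|K(g)|\lesssim R^{d/2+(n+3)\eps}.
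\]
It remains to choose $\eps$ with $d/2+(n+3)\eps\le s_0$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:schr}]
Let $\sigma_1=\jt^{1/2}\log\jt$ and $\sigma_2=\jt\sigma_1$. Corollary~\ref{cor:diff} gives $\norm{x_1\K_{it}}_2\lesssim\sigma_1$. Since $u\delta_e=0$, formulas \eqref{eq:duhamel} and \eqref{eq:uL} and the same corollary give $\norm{u\K_{it}}_2\lesssim\sigma_2$. By Lemma~\ref{lem:box} with $\rho=12\jt$ and by \eqref{eq:tail},
\[
\norm{\K_{it}}_1\lesssim(\jt^d\log^3\jt)^{1/2}\quad\text{for all }t\in\R.
\]
This is the claim for $p=1$ and $p=\infty$. Interpolate with $\norm{e^{itL}}_{2\to2}=1$.
\end{proof}

\section{Sharpness of the regularity bounds}\label{sec:sharp}

The lower bounds come from central frequencies $|\theta|\lesssim1/t$. Our argument is modelled on the one for sub-Laplacians in \cite{MMN23}, with a semiclassical approximation in place of the wave parametrix.

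\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:schr}]
The operator $e^{itL}$ equals its transpose. It thus has the same norm on $\ell^p$ and $\ell^{p'}$, and this norm is at least $1$ by interpolation. So we may assume that $1\le p\le2$ and that $t$ is large. By complex conjugation, it suffices to consider $e^{itP}$, where $P=1-L$. Let $\hat f(\xi,\eta,\theta)$ be the Fourier transform of $f$ as a function on $\Z^d$. Then
\[
\widehat{Pf}=\sum_{j=1}^n\Big(2\alpha_j\cos\xi_j\,\hat f+\beta_je^{i\eta_j}\hat f(\xi-\theta e_j,\eta,\theta)+\beta_je^{-i\eta_j}\hat f(\xi+\theta e_j,\eta,\theta)\Big).
\]

\smallskip
(1) \textit{The phase.} Write $\partial_j=\partial_{\xi_j}$. We solve
\begin{equation}\label{eq:eikonal}
\partial_\sigma\Phi=\sum_{j=1}^n(2\alpha_j\cos\xi_j+2\beta_j\cos\psi_j),\qquad\psi_j=\eta_j-v\,\partial_j\Phi,\qquad\Phi|_{\sigma=0}=0
\end{equation}
for $\Phi=\Phi(\sigma,\xi,\eta,v)$, where $\eta\in\T^n$ and $v\in\R$ are parameters. The characteristics satisfy
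\[
\dot\xi_j=-2v\beta_j\sin(\eta_j-v\zeta_j),\qquad\dot\zeta_j=-2\alpha_j\sin\xi_j,\qquad\zeta(0)=0.
\]
For $v=0$, the map $\xi(0)\mapsto\xi(\sigma)$ is the identity. Hence there is $v_0>0$ such that \eqref{eq:eikonal} has a smooth solution on $[0,1]\times\T^{2n}\times[-v_0,v_0]$. Comparing powers of $v$ in \eqref{eq:eikonal} gives
\[
\Phi|_{\sigma=1}=\sum_{j=1}^n\Big(2\alpha_j\cos\xi_j+2\beta_j\cos\eta_j-2v\alpha_j\beta_j\sin\xi_j\sin\eta_j-\tfrac43v^2\kappa_j\Big)+O(v^3),
\]
where
\[
\kappa_j=\alpha_j\beta_j(\beta_j\cos\xi_j\sin^2\eta_j+\alpha_j\sin^2\xi_j\cos\eta_j).
\]
Consider the Hessian of $\Phi|_{\sigma=1}$ in $(\xi,\eta,v)$ at the point $\omega_0$ where $\xi_j=\eta_j=\pi/4$ and $v=0$. Its $(\xi,\eta)$-block is diagonal, with the nonzero entries $-2\alpha_j\cos\xi_j$ and $-2\beta_j\cos\eta_j$. The Schur complement of this block is
\[
\sum_j\big(-\tfrac83\kappa_j+2\kappa_j\big)=-\tfrac23\sum_j\kappa_j\ne0.
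\]
So the Hessian is nondegenerate at $\omega_0$.

\smallskip
(2) \textit{An approximate solution.} Let $\Psi(\sigma,\xi,\eta,v)$ solve the transport equation
\[
\partial_\sigma\Psi=\sum_{j=1}^n\beta_j\big(2v\sin\psi_j\,\partial_j\Psi-v^2\cos\psi_j\,(\partial_j^2\Phi)\Psi\big),
\]
with a nonzero smooth initial value supported close to $\omega_0$. The characteristics move $\xi$ by $O(|v|)$ and fix $(\eta,v)$, so $\Psi(\sigma,\cdot)$ remains supported close to $\omega_0$. For $0\le r\le t$, define $w_r$ on $\Gamma$ by
\[
\hat w_r(\xi,\eta,\theta)=(\Psi e^{it\Phi})(r/t,\xi,\eta,t\theta),\qquad|\theta|\le\pi.
\]
With $\theta=v/t$, Taylor's formula shows that $\Psi e^{it\Phi}$, evaluated at $\xi\mp\theta e_j$, equals
\[
e^{it\Phi}e^{\mp iv\partial_j\Phi}\Big(\Psi\mp\frac vt\partial_j\Psi+\frac{iv^2}{2t}(\partial_j^2\Phi)\Psi\Big)+O(t^{-2}).
\]
By the equations for $\Phi$ and $\Psi$, the Fourier transform of $(\partial_r-iP)w_r$ is therefore $O(t^{-2})$. It is supported in $|\theta|\le v_0/t$. Integrating over $0\le r\le t$ gives
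\begin{equation}\label{eq:wkb}
\norm{e^{itP}w_0-w_t}_2\lesssim t^{-3/2},\qquad\text{while }\norm{w_0}_2\sim t^{-1/2}.
\end{equation}

\smallskip
(3) \textit{Dispersion.} The function $w_0$ is $t^{-1}$ times a fixed Schwartz function of $(x,y,u/t)$, so $\norm{w_0}_p\lesssim t^{-1+1/p}$. Moreover,
\[
w_t(g)=\frac1{(2\pi)^dt}\int\Psi(1,\xi,\eta,v)\,e^{i(t\Phi(1,\xi,\eta,v)+x\cdot\xi+y\cdot\eta+uv/t)}\,d\xi\,d\eta\,dv.
\]
If the support of $\Psi$ is small enough, stationary phase gives $\norm{w_t}_\infty\lesssim t^{-1-d/2}$, uniformly in the linear part of the phase; see \cite[Chapter~VIII]{St93}. Interpolating with $\norm{w_t}_2\sim t^{-1/2}$, we get
\[
\norm{w_t}_{p'}\lesssim t^{-1/p}\,t^{-d(1/p-1/2)}.
\]
By \eqref{eq:wkb},
\[
t^{-1}\lesssim|(e^{itP}w_0,w_t)|\le\norm{e^{itP}}_{p\to p}\norm{w_0}_p\norm{w_t}_{p'}\lesssim\norm{e^{itP}}_{p\to p}\,t^{-1-d(1/p-1/2)}.
\]
This is the desired lower bound.
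\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(3)]
Let $\chi_0\in C_c^\infty(\R)$ be equal to $1$ on $[0,2]$, and let $F_t(\lambda)=e^{it\lambda}\chi_0(\lambda)$ for $t\ge2$. Then $F_t(L)=e^{itL}$ and $\norm{F_t}_{C^s_\sloc}\lesssim t^s$. By Theorem~\ref{thm:schr}, the estimate in part (2) forces $s\ge d\,|1/p-1/2|$. If the estimate in part (1) holds, then interpolation with $\ell^2$ gives $\norm{e^{itL}}_{p\to p}\lesssim t^{s(2/p-1)}$ for $1<p<2$. Theorem~\ref{thm:schr} then forces $s\ge d/2$.
\end{proof}

\end{document}
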